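\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\Fp}{\overline{\mathbf F}_p}

\begin{document}

\title{Singular supports, Frobenius, and moduli spaces of perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct coarse moduli spaces, up to perfection, for semisimple perverse sheaves with finite coefficients on a projective scheme of any dimension in characteristic $p$. The singular support may move and the ramification may be wild. If the scheme is smooth with ample cotangent bundle, the sheaves with a given Euler characteristic form a proper algebraic space. Over $\Fp$ this space is projective, with a polarization defined by the characteristic cycle.

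The construction rests on a converse to the definition of the singular support, which we prove by microlocalization: a universally locally acyclic complex becomes non-characteristic after a Frobenius pull-back of the base.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a projective scheme over an algebraically closed field $k$ of characteristic $p>0$, and let $\Lambda$ be a finite field of characteristic $\ell\neq p$. A perverse sheaf of $\Lambda$-modules on $X$ can vary in two ways. Its singular support \cite{Be} can move, as in characteristic zero. Its wild ramification can also vary while the characteristic cycle \cite{CC} stays fixed, as for the Artin--Schreier sheaves $\mathcal L_\psi(af)$ with $a\neq0$. Both kinds of families degenerate: tame branch points merge into wild ones, and the nearby cycles of $\mathcal L_\psi(af)$ at $a=\infty$ vanish wherever $f$ is smooth. We construct moduli spaces for these variations.

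A \emph{family} over a scheme $T$ is a complex $\F\in D^b_c(X\times T,\Lambda)$ that is universally locally acyclic (ULA) over $T$ and has perverse geometric fibers $\F_t$. The class $[\F_t]$ in the Grothendieck group amounts to the semisimplification of $\F_t$. \'Etale sheaves are insensitive to universal homeomorphisms, so by a \emph{map} of schemes or algebraic spaces we mean a morphism between their perfections.

Consider a condition on the classes of perverse sheaves on $X_\kappa$, where $\kappa$ runs through the algebraically closed extensions of $k$. A \emph{coarse moduli space} is a separated algebraic space $M$ of finite type, with bijections, functorial in $\kappa$, between $M(\kappa)$ and the set of classes satisfying the condition, such that:
\begin{itemize}
\item[(M1)] For every family over $T$ whose fibers satisfy the condition, $t\mapsto[\F_t]$ is given by a map $T\to M$.
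\item[(M2)] For some family this map is proper and surjective.
\end{itemize}
These properties determine the perfection of $M$, by Lemma \ref{descent}.

\begin{theorem}[Theorem \ref{proper}]\label{introA}
Let $X$ be a smooth connected projective scheme with ample cotangent bundle, and let $e$ be an integer. The semisimple perverse sheaves with $\chi(X,\F)=e$ have a coarse moduli space $M_e(X)$, and it is proper. If $k=\Fp$, then $M_e(X)$ is a projective scheme.
\end{theorem}

Neither the support, the rank nor the ramification is fixed here. For example, $M_e(X)$ contains the $e$-th symmetric power of $X$ as the locus of sheaves with finite support. Some positivity is needed: on $\PP^2$, the classes in a single family may fail to form an algebraic space (Section \ref{ssAS}). For arbitrary $X$ we therefore fix another invariant. Choose an embedding $X\subseteq\PP^n$ and put
\[
\rho(\F)=\chi_c(X\setminus Y,\F)
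\]
for a general cubic hypersurface $Y$.

\begin{theorem}[Theorem \ref{general}]\label{introB}
Let $X\subseteq\PP^n$ be any closed subscheme, and let $e$ be an integer. The semisimple perverse sheaves on $X$ with $\rho(\F)=e$ have a coarse moduli space $N_e(X)$, and it is a separated scheme of finite type. The characteristic cycle defines a map from $N_e(X)$ to the Chow variety of $\PP(T^*\PP^n)$.
\end{theorem}

Both theorems depend on a microlocal description of families. By the definition of the singular support, an $SS(\F)$-transversal morphism is locally acyclic. The converse fails in characteristic $p$. We show that Frobenius alone accounts for the failure. For a smooth scheme $T$, let $T_m\to T$ denote the $m$-th iterate of the $k$-linear Frobenius.

\begin{theorem}[Theorem \ref{horizontal}]\label{introC}
Let $X$ and $T$ be smooth, let $\F\in D^b_c(X\times T,\Lambda)$, and let $\F_m$ be its pull-back to $X\times T_m$. Then $\F$ is ULA over $T$ if and only if
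\begin{equation}\label{eqhor}
SS(\F_m)\subseteq T^*X\times T^*_{T_m}T_m\qquad\text{for all large }m.
\end{equation}
\end{theorem}

We outline the proofs. Saito, Xiong and Yang \cite{SXY} identify $SS(\F)$ with the support of the Fourier transform of a specialization $\nu\mathcal Hom(\F,\F)$ along the diagonal. We deform the diagonals of $X$ and $T$ with independent parameters $u$ and $v$. The specialization for $\F_m$ is computed along the curve $v=u^{p^m}$. For large $m$ it agrees with the one computed along $v=0$, which is constant in the tangent directions of $T$. This gives \eqref{eqhor}.

After a Frobenius pull-back, the characteristic cycle of a family is thus a cycle on $T^*X\times T$. Intersecting it with the zero section and with a hyperplane of $X$ gives a divisor class $\lambda(\F)$ on $T$. If $\Omega_X$ is ample, we prove in Theorem \ref{positive} that $\lambda(\F)$ is nef, and that it is big when the family has maximal variation. The moving singular support is controlled by the positivity of Chern classes. The remaining, purely wild, variation is controlled by applying Cartier operators to the Taylor series of a covering. Keel's theorem \cite{Ke} then yields Theorem \ref{introA}. We deduce Theorem \ref{introB} by pulling back to coverings of $\PP^n$ with ample cotangent bundle.

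Moduli spaces of wild coverings were constructed by Harbater \cite{Ha} for $p$-groups over an affine curve, and by Tonini and Yasuda \cite{TY} over a formal punctured disc. Abramovich and Romagny \cite{AR} compactified the moduli of cyclic coverings of degree $p$ of curves. We know of no earlier construction for constructible sheaves in characteristic $p$ in higher dimension. Hansen and Scholze \cite{HS} proved that ULA complexes satisfy the valuative criterion of properness, and Abe \cite{Abe} studied a closely related presheaf of classes modeled on relative cycles. Theorem \ref{introA} supplies representability. The closest predecessor of Theorem \ref{introC} is due to Saito \cite[Section 1.5]{Cond}. Using alterations, he showed that local acyclicity over a curve implies transversality after some ramified covering of the curve. A different relative singular support was studied by Hu and Yang \cite{HY}.

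Two ideas are borrowed from other subjects. Our use of Keel's theorem on perfect schemes follows Bhatt and Scholze \cite{BS}. The finiteness property of Cartier operators is the mechanism behind Christol's theorem \cite{Ch} and behind Frobenius proofs of global generation such as \cite{Kr}.

Section \ref{sULA} treats families and proves Theorem \ref{introC}. Section \ref{sCC} constructs $\lambda(\F)$ and proves its positivity. Section \ref{sM} constructs the moduli spaces.

\subsection*{Notation and Conventions}

\begin{enumerate}
\item[(1)] Unless otherwise stated, schemes and algebraic spaces are separated and of finite type over $k$. Functors are derived. The source of an \emph{alteration} of a projective scheme is required to be smooth and projective; such alterations exist by \cite{dJ}.

\item[(2)] Let $\F$ be a constructible complex on a smooth scheme $Y$. The set $SS(\F)$ is of pure dimension $\dim Y$, and it is the union of the singular supports of the perverse constituents. It lies in the zero section only if $\F$ is locally constant \cite{Be}. The cycle $CC(\F)$ is additive. For perverse $\F$ it is effective with support $SS(\F)$ \cite[Lemma 5.13, Proposition 5.14]{CC}. Both commute with closed immersions and with extension of $k$.

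\item[(3)] If $h\colon W\to Y$ is $SS(\F)$-transversal, then $SS(h^*\F)\subseteq h^\circ SS(\F)$, and $h^*[\dim W-\dim Y]$ preserves the perversity of $\F$. If $h$ is properly transversal, then $CC(h^*\F)=h^!CC(\F)$, where $h^!$ includes the sign $(-1)^{\dim W-\dim Y}$ \cite[Theorem 7.6, Lemma 8.6]{CC}. We also use the Milnor formula and the index formula \cite[Theorems 5.9 and 7.13]{CC}.
\end{enumerate}

\section{Local acyclicity and singular supports}\label{sULA}

\subsection{Families of perverse sheaves}

We recall the results of Hansen and Scholze that we need.

\begin{theorem}[{\cite[1.7--1.10, 1.12]{HS}}]\label{HS}
Let $Y\to S$ be a separated morphism of finite presentation of quasi-compact separated $k$-schemes, not necessarily of finite type.

{\rm 1.} If $S$ is the spectrum of a valuation ring with algebraically closed fraction field, restriction is an equivalence from the ULA complexes on $Y$ to the constructible complexes on the generic fiber. Over a cofiltered limit of affine bases, ULA complexes and their morphisms descend to a finite stage.

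{\rm 2.} Let $S$ be smooth and connected of dimension $d$, and let $\F$ be ULA with perverse generic fiber. Then all fibers of $\F$ are perverse, $\F[d]$ is perverse, and every non-zero subquotient of $\F[d]$ has non-zero generic fiber.
\end{theorem}

In the situation of 2, $\F[d]$ is the intermediate extension of its generic fiber, and the class of the generic fiber determines $[\F]$.

\begin{lemma}\label{extend}
Let $T_0$ be an integral projective scheme with function field $K$, and let $\G$ be a perverse sheaf on $X_{\bar K}$. There exist an alteration $T\to T_0$ and a family over $T$ with geometric generic fiber $\G$.
\end{lemma}

\begin{proof}
By Theorem \ref{HS}.1, every valuation ring of $\bar K/k$ contains a finitely generated $k$-algebra over which $\G$ has a ULA model. The Riemann--Zariski space is quasi-compact, so finitely many such algebras $A_i$ suffice. Choose an alteration $T$ that dominates projective closures of all the $\operatorname{Spec}A_i$, and over whose function field the models become isomorphic. The inverse images of the $\operatorname{Spec}A_i$ cover $T$. By Theorem \ref{HS}.2, the pull-backs of the models are, up to shift, restrictions of the intermediate extension of their common generic fiber. This extension gives the family.
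\end{proof}

\begin{lemma}\label{closed}
Let $\F$ and $\G$ be families over $T$. The set $E$ of points of $T$ at which the geometric fibers have the same class is closed.
\end{lemma}

\begin{proof}
By Theorem \ref{HS}.1, a valuation ring with algebraically closed fraction field defines a specialization homomorphism of Grothendieck groups that is compatible with families. Hence $E$ is stable under specialization.

Suppose that $t\notin E$. There are a smooth connected stratum $U\subseteq X_{\bar t}$ and a connected Galois covering of $U$ trivializing the cohomology sheaves of both fibers, such that $[\F_{\bar t}]-[\G_{\bar t}]$ gives a non-zero virtual representation of the Galois group. These data spread out over a generically finite covering of $\overline{\{t\}}$, and the covering of $U$ stays geometrically connected over a dense open subset. So $E\cap\overline{\{t\}}$ is not dense in $\overline{\{t\}}$. Noetherian induction finishes the proof.
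\end{proof}

A family $\F$ over $T$ therefore defines a closed equivalence relation
\[
R_\F=\{(t,t')\mid[\F_t]=[\F_{t'}]\}\subseteq T\times T.
\]
If $T$ is integral, we say that $\F$ has \emph{maximal variation} if the projection $R_\F\to T$ is generically finite.

\subsection{Frobenius pull-back}

Let $X$ and $T$ be smooth. We identify $T^*X\times T$ with $T^*X\times T^*_TT$, and call a complex on $X\times T$ \emph{horizontal} if its singular support lies in $T^*X\times T$. For any morphism $g\colon T'\to T$ of smooth schemes, $1\times g$ is transversal to $T^*X\times T$. Hence the pull-back $g^*\F$ of a horizontal complex is horizontal.

\begin{theorem}\label{horizontal}
A complex $\F\in D^b_c(X\times T,\Lambda)$ is ULA over $T$ if and only if $\F_m$ is horizontal for all large $m$.
\end{theorem}

\begin{proof}
If $\F_m$ is horizontal, the projection to $T_m$ is $SS(\F_m)$-transversal. So $\F_m$ is ULA, and so is $\F$.

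Assume that $\F$ is ULA. We may enlarge $\Lambda$ so that the Fourier transform is defined. For a smooth scheme $Y$, let $A_Y\to\A^1$ be the deformation of $Y\times Y$ to the normal bundle $TY$ of the diagonal. For a complex $\G$ on $Y$, let $\nu(\G)$ be the geometric nearby cycles on $TY$ of the pull-back of $D_Y\G\boxtimes\G$. By \cite[Theorem 3.3.6]{SXY}, $SS(\G)$ is the support of the Fourier transform of $\nu(\G)$. By \cite[Corollary 2.1.10]{SXY}, it therefore suffices to show that the complex $\nu(\F_m)$ on $TX\times TT_m$ is a pull-back from $TX\times T_m$.

Consider $\mathcal D=A_X\times A_T\to\A^2=\operatorname{Spec}k[u,v]$, and let $\mathcal K$ be the pull-back to $\mathcal D$ of $\mathscr H=D_{X\times T}\F\boxtimes\F$. For $q=p^m$, let $\Psi_q$ be the nearby cycles of $\mathcal K$ at the origin along the curve $v=u^q$. Let $\Psi_\infty$ be those along $v=0$. They are complexes on $TX\times TT$.

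Over $v=0$ we have $\mathcal D=A_X\times TT$, and $\mathcal K$ comes from $A_X\times T$. By smooth base change, $\Psi_\infty$ is a pull-back from $TX\times T$. Next, the Frobenius of $T_m$ induces the Frobenius $A_{T_m}\to A_T$, which lies over $u\mapsto u^q$. We have $A_{X\times T_m}=A_X\times_{\A^1}A_{T_m}$ by \cite[Proposition 2.2.7]{SXY}, so this scheme maps by a universal homeomorphism onto the restriction of $\mathcal D$ to $v=u^q$. Hence $\nu(\F_m)$ is the pull-back of $\Psi_q$. It remains to prove that $\Psi_q\simeq\Psi_\infty$ for large $q$.

The complex $\mathscr H$ is ULA over $T\times T$, by \cite[Theorem 2.16]{LZ}. Over $u\neq0$ we have $\mathcal D=X\times X\times\mathbf G_m\times A_T$. There $\mathcal K$ is ULA over $\mathbf G_m\times A_T$ by base change, and hence over $\mathbf G_m\times\A^1$, since $A_T\to\A^1$ is smooth.

Let $V$ be a valuation ring of an algebraic closure of $k(u,v)$ above the rank two valuation defined by the flag $0\in\{v=0\}$. By Theorem \ref{HS}.1, the generic fiber of $\mathcal K$ extends to a ULA complex $\mathcal K'$ over $V$, and $\mathcal K'\simeq\mathcal K$ over $V[1/u]$. Both $\mathcal K'$ and this isomorphism descend to a normal surface $S=\operatorname{Spec}B$ with $k[u,v]\subseteq B\subseteq V$. The two non-zero primes of $V$ define a closed point $s\in S$ above the origin and a curve $C_\infty\ni s$ on which $v=0$ and $u\not\equiv0$.

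Let $E_i$ be the components of $\{u=0\}$ through $s$, and take $q>\operatorname{ord}_{E_i}(v)$ for all $i$. We claim that there is a curve $C_q\ni s$ on which $v=u^q$ and $u\not\equiv0$. Otherwise every component of $\{v=u^q\}$ through $s$ is one of the $E_i$. The function $v/(v-u^q)$ then has no pole through $s$, so it is regular at $s$. It equals $1$ on each $E_i$ and $0$ on $C_\infty$, which is a contradiction.

Restrict $\mathcal K'$ to the henselization, at a point above $s$, of the normalization of $C_q$ or $C_\infty$. The restriction is ULA and has the same generic fiber as $\mathcal K$. Nearby cycles are invariant under change of trait \cite[Proposition 3.7]{TF}, so $\Psi_q\simeq\mathcal K'_s\simeq\Psi_\infty$.
\end{proof}

\begin{corollary}
A smooth morphism $f\colon Y\to T$ of smooth schemes is ULA relatively to $\F$ if and only if, for large $m$, the morphism $Y\times_TT_m\to T_m$ is transversal to the singular support of the pull-back of $\F$.
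\end{corollary}

\begin{proof}
Apply Theorem \ref{horizontal} to the direct image of $\F$ by the graph $Y\to Y\times T$.
\end{proof}

\section{Characteristic cycles of families}\label{sCC}

In this section, $X$ is smooth, connected and projective, of dimension $n\geq1$.

\subsection{Base change}

For a horizontal complex $\F$ over a smooth connected scheme $T$ of dimension $d$, we put
\[
\gamma(\F)=(-1)^dCC(\F)\in Z_{n+d}(T^*X\times T).
\]
If $\F$ is a family, this cycle is effective with support $SS(\F)$, by Theorem \ref{HS}.2.

\begin{proposition}\label{basechange}
Let $\F$ be horizontal, and let $g\colon T'\to T$ be a morphism of smooth schemes.

{\rm 1.} If $SS(\F)\times_TT'$ has dimension at most $n+\dim T'$, for example if $g$ is flat, then $\gamma(g^*\F)=g^*\gamma(\F)$ as cycles.

{\rm 2.} In general, this equality holds in ${\rm CH}(T^*X\times T')_{\mathbf Q}$.
\end{proposition}

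\begin{proof}
1. The morphism $1\times g$ is properly transversal.

2. We first treat the inclusion $i\colon T'\to T$ of the zero fiber of a smooth function $t\colon T\to\A^1$. Choose $r\geq2$ prime to $p$, and let $f\colon\widetilde T\to T$ be the covering $s^r=t$. Over $t\neq0$, the sheaf $f_*\Lambda$ has rank $r$ and monodromy of order prime to $p$. Complexes with the same wild ramification have the same characteristic cycle \cite[Theorem 0.1]{SY}. Hence
\begin{equation}\label{eqtame}
CC(f_*f^*\F)=r\,CC(\F)-(r-1)\,CC(i_*i^*\F).
\end{equation}

Abe's theorem \cite[Introduction]{Abe} states that $CC(h_*\G)=h_!CC(\G)$ in ${\rm CH}(h_\circ SS(\G))[1/p]$ for a proper morphism $h$ of smooth schemes. We apply it to $h=1\times f$ and $\G=f^*\F$, whose characteristic cycle is the flat pull-back of $CC(\F)$ by 1. A covector killed by $df$ has the form $\tau\,dt$, and $df(\tau\,dt)=rs^{r-1}\tau\,ds$. So $h_!CC(\G)$ is the push-forward of the intersection of $CC(\G)\times\A^1_\tau$ with the divisor of $s^{r-1}\tau$.

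The part $\tau\neq0$ of $h_\circ(T^*X\times\widetilde T)$ is $T^*X\times T'\times\mathbf G_m$. On it, $h_!CC(\G)$ restricts to $(r-1)\,i^*CC(\F)\times\mathbf G_m$, where $i^*$ is the Gysin map, and \eqref{eqtame} restricts to $-(r-1)\,CC(i^*\F)\times\mathbf G_m$. Taking the product with $\mathbf G_m$ is an isomorphism on Chow groups. This proves the assertion for $i$.

Now let $g$ be any closed immersion. Let $b\colon M\to T$ be the deformation to the normal bundle $N$, and let $i\colon N\to M$ be the zero fiber. By 1, the class $\gamma(b^*\F)-b^*\gamma(\F)$ vanishes on $M\setminus N=T\times\mathbf G_m$, so it lies in the image of $i_*$. Since $N$ is a principal divisor, $i^*i_*=0$. The first case therefore gives the assertion for $bi$. This morphism is the composition of $g$ with the vector bundle $N\to T'$, so the assertion for $g$ follows from 1 and homotopy invariance. Finally, every $g$ is a closed immersion followed by a smooth morphism.
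\end{proof}

\subsection{Degrees of conical cycles}

Fix a very ample class $H$ on $X$. Let $\varpi\colon P\to X$ be the bundle of lines in $T^*X$, and put $\Q=\varpi^*\Omega_X/\OO_P(-1)$. A twist $(s)$ means the twist by $sH$. Fix a very ample class $\zeta=c_1(\OO_P(1))+cH$ such that $\zeta-H$ is ample.

Let $\Gamma$ be a conical cycle of dimension $n+d$ on $T^*X\times T$. Let $m_0$ be the multiplicity of the zero section, and let $\PP\Gamma$ be the projectivization of the remaining part, a cycle on $P\times T$. The excess intersection formula gives
\begin{equation}\label{eqzero}
0^!\Gamma=m_0\,c_n(\Omega_X)\cap[X\times T]+\varpi_*\bigl(c_{n-1}(\Q)\cap\PP\Gamma\bigr).
\end{equation}
For a perverse sheaf $\F$ on $X_\kappa$, we take $\Gamma=CC(\F)$ and define
\[
\deg\F=m_0+(\zeta^{n-1}\cdot\PP CC(\F)).
\]
This integer is additive, and it is positive if $\F\neq0$.

\begin{lemma}\label{dominate}
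Assume that $\Omega_X(s)$ is ample. Then $c_n(\Omega_X(s))>0$, and there exists $\epsilon>0$ such that every effective cycle $Z$ of dimension $r\geq n-1$ on $P_\kappa$ satisfies
\[
(c_{n-1}(\Q(s))\,H^{r-n+1}\cdot Z)\geq\epsilon\,(\zeta^r\cdot Z).
\]
\end{lemma}

\begin{proof}
Chern classes of ample bundles are numerically positive, and those of nef bundles are non-negative \cite{FL}, \cite[Section 12.1]{Fu}. This gives the first assertion. Choose $\delta=p^{-m}$ so small that the rational twist $\Omega_X(s-\delta)$ is ample; the twist becomes integral after a Frobenius pull-back. The quotient $\Q'=\Q(s-\delta)$ is nef, so the numbers $e_i=(c_i(\Q')H^{r-i}\cdot Z)$ are non-negative. They vanish for $i\geq n$. The left side of the inequality is $\sum_{i<n}\delta^{n-1-i}e_i$.

Put $d_i=(\zeta^iH^{r-i}\cdot Z)$. By the Whitney formula, for every $i\geq0$ we have $c_i(\Q')=\zeta^i+\sum_{j<i}\beta_{ij}\zeta^j$, with fixed polynomials $\beta_{ij}$ in $H$ and the Chern classes of $X$. The degree of such a fixed class on an effective cycle of $X$ is bounded in absolute value by a constant times the $H$-degree of the cycle. Applying this to the effective class $\varpi_*(\zeta^j\cap Z)$, we get $d_i\leq e_i+C\sum_{j<i}d_j$, with $C$ independent of $Z$ and $\kappa$. By induction, $d_r$ is bounded by a constant times $\sum e_i$.
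\end{proof}

\begin{corollary}\label{degree}
Let $\F$ be a perverse sheaf on $X_\kappa$.

{\rm 1.} If $\Omega_X$ is ample, then $\deg\F\leq C\chi(X_\kappa,\F)$ for a constant $C$.

{\rm 2.} If $X=\PP^n$, then every smooth cubic $Y$ that is properly $SS(\F)$-transversal satisfies
\begin{equation}\label{eqrho}
\chi_c(X_\kappa\setminus Y,\F)=\rho(\F)=m_0\,c_n(\Omega_X(3))+(c_{n-1}(\Q(3))\cdot\PP CC(\F)).
\end{equation}
In particular, $\deg\F\leq C\rho(\F)$ for a constant $C$.
\end{corollary}

\begin{proof}
1. Combine the index formula, \eqref{eqzero} and Lemma \ref{dominate}.

2. Over $Y$, transversality makes the conormal bundle $\OO_X(-3)$ a subbundle of $\Q$ along $\PP SS(\F)$. The pull-back formula and the index formula give
\[
-\chi(Y,\F)=m_0\,c_{n-1}(\Omega_Y)+\bigl(3H\,c_{n-2}(\Q/\OO_X(-3))\cdot\PP CC(\F)\bigr).
\]
Add $\chi(X_\kappa,\F)$, and use the identity $c_r(\mathcal E(3))=c_r(\mathcal E)+3H\,c_{r-1}(\mathcal E-\OO_X(-3))$ for a bundle $\mathcal E$ of rank $r$. This gives \eqref{eqrho}. The inequality follows because $\Omega_X(3)$ is ample.
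\end{proof}

\subsection{Cartier operators}

Let $K$ be a perfect field, and let $L$ be a finite separable extension of $K(x)=K(x_1,\dots,x_a)$. For $q=p^m$, every $y\in L$ is uniquely a sum
\begin{equation}\label{eqCartier}
y=\sum_{0\leq\alpha_i<q}x^\alpha\,C_{q,\alpha}(y)^q.
\end{equation}
Let $\mathcal B$ be the integral closure of $\OO_{\PP^a}$ in $L$, and let $\mathcal B^\vee\subseteq L$ be its dual for the trace form.

\begin{lemma}\label{Cartier}
If $y$ is integral over $K[x]$, then $C_{q,\alpha}(y)\in{\rm H}^0(\PP^a,\mathcal B^\vee)$ for all large $q$ and all $\alpha$.
\end{lemma}

\begin{proof}
The trace commutes with $q$-th powers, so
\[
\operatorname{Tr}(C_{q,\alpha}(y)z)=C_{q,\alpha}(\operatorname{Tr}(yz^q)).
\]
If $z$ is integral over $K[x]$, this is a polynomial. If $z$ is integral at the hyperplane at infinity, the degree of $\operatorname{Tr}(yz^q)$ is bounded by a constant $c$ depending only on $y$. For $f\in K(x)$ we have $\deg C_{q,\alpha}(f)\leq(\deg f)/q$, as one sees by writing $f=g/h^q$ with polynomials $g$ and $h$. So the right side has degree $\leq0$ once $q>c$.
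\end{proof}

The next proposition says that a covering with fixed branch locus can have maximal variation only if it degenerates along a big divisor.

\begin{proposition}\label{constant}
Let $T$ be a normal integral projective scheme with function field $K$, and let $D$ be an effective Cartier divisor that is nef and not big. Let $T^\circ$ be a smooth open subscheme meeting every prime divisor not contained in $D$. For finitely many $j$, let $U_j$ be smooth and connected, and let $\G_j$ be a locally constant constructible sheaf on $U_j\times T^\circ$. Then there is an algebraically closed subfield $k\subseteq\kappa_0\subsetneq\bar K$ such that each $\G_j|_{\bar K(U_j)}$ is defined over $\kappa_0(U_j)$.
\end{proposition}

\begin{proof}
Choose a point $u_j\in U_j(k)$ and a torsor $Y_j\to U_j\times T^\circ$ under a finite group that trivializes $\G_j$. After replacing $T$ by its normalization in a connected finite \'etale covering of $T^\circ$, we may assume that each $Y_j$ has a section over $u_j\times T^\circ$.

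Let $d=\dim T$, let $A$ be ample, and let $\nu<d$ be the largest integer with $(D^\nu A^{d-\nu})>0$. Give a prime divisor $v$ of $T$ the weight $w_v=(D^\nu A^{d-\nu-1}\cdot v)\geq0$. Some weight is positive, the components of $D$ have weight zero, and $\sum_vw_v\,v(f)=0$ for $f\in K^\times$. Hence
\[
K_0=\{f\in K\mid v(f)\geq0\text{ whenever }w_v>0\}
\]
is a field on which a non-trivial valuation of $K$ is trivial. Its algebraic closure $\kappa_0$ is therefore different from $\bar K$. We extend the valuations to the perfect closure $K'$ of $K$.

Fix $j$ and drop it from the notation. Shrink $U$ so that it has \'etale coordinates $x$ centered at $u$. The component $Y'$ of $Y_K$ through the section is a geometrically connected Galois covering of $U_K$. Choose a generator $y$ of $K(Y')$ over $K(x)$ that is integral over $K[x]$, and expand it along the section as $y=\sum a_\beta x^\beta$. The poles of $y$ on the closure of $Y'$ in $Y$ lie over divisors of $T^\circ$. So there is an effective divisor $B=\sum b_vv$ such that
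\[
v(a_\beta)\geq-b_v\qquad\text{for all $\beta$ and all $v$ with }w_v>0.
\]
We have $C_{q,\alpha}(y)=\sum_\beta a_{q\beta+\alpha}^{1/q}x^\beta$, and these coefficients have valuation $\geq-b_v/q$.

Let $S_m\subseteq K'[[x]]$ be the $K'$-span of all $C_{q,\alpha}(y)$ with $q\geq p^m$. These spaces decrease, and they are eventually finite-dimensional by Lemma \ref{Cartier}. So they stabilize to a space $S$, of dimension $r$ say. By \eqref{eqCartier}, $S$ generates the field $K'(Y')$ over $K'(x)$.

Let $f=\mu/\mu'$ be a ratio of two non-zero maximal minors of the matrix of coefficients of a basis of $S$. It does not depend on the basis. For any large $m$, we may compute it with a basis chosen among the given generators of $S_m$. The product formula gives
\[
\sum_vw_v\max(0,-v(f))=-\sum_vw_v\min(v(\mu),v(\mu'))\leq\frac r{p^m}\sum_vw_vb_v .
\]
Letting $m\to\infty$, we find that $f$ lies in the perfect closure of $K_0$. Hence $S$ has a basis $S_0\subseteq\kappa_0[[x]]$.

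The field $L_0=\kappa_0(U)(S_0)$ lies in the fraction field of $\kappa_0[[x]]$, so it is linearly disjoint from $\bar K$ over $\kappa_0$. Moreover $L_0\bar K=\bar K(Y')$. Since $\kappa_0$ is algebraically closed, $L_0/\kappa_0(U)$ is Galois with the same group as $\bar K(Y')/\bar K(U)$. The representation of this group defining $\G$ gives the descent.
\end{proof}

\subsection{Positivity}\label{sspos}

Let $\F$ be a horizontal family over a smooth connected projective scheme $T$ of dimension $d$. We define a divisor class on $T$ by
\[
\lambda(\F)={\rm pr}_{T*}\bigl(H\cap0^!\gamma(\F)\bigr)={\rm pr}_{T*}\bigl(c_{n-1}(\Q)H\cap\PP\gamma(\F)\bigr),
\]
where the second equality is \eqref{eqzero}. By Proposition \ref{basechange}.2, its image in ${\rm Pic}(T)_{\mathbf Q}$ commutes with pull-back.

Over a dense open subset of $T$, the fiber of $\gamma(\F)$ at $t$ is $CC(\F_t)$, by Proposition \ref{basechange}.1. The Chow form of $\PP CC(\F_t)$ for the embedding $\zeta$ defines a rational map $\varphi$ from $T$ to a projective space. We call it the \emph{Chow map}. It becomes a morphism after an alteration.

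\begin{theorem}\label{positive}
Assume that $\Omega_X$ is ample.

{\rm 1.} The class $\lambda(\F)$ is nef.

{\rm 2.} If $d=1$, the degree of $\lambda(\F)$ depends only on the class of the geometric generic fiber.

{\rm 3.} If $\F$ has maximal variation, then $\lambda(\F)$ is big.
\end{theorem}

\begin{proof}
1. We may assume that $d=1$. Then $\PP\gamma(\F)$ pushes forward to an effective $n$-cycle on $P$, and Lemma \ref{dominate} applies with $s=0$.

2. Suppose that two horizontal families have geometric generic fibers of the same class. After a finite covering of $T$, their generic fibers have the same class. By Theorem \ref{HS}.2 they have the same class on $X\times T$, and hence the same characteristic cycle.

3. We may replace $T$ by alterations. Write $\lambda=\lambda(\F)$. We first reduce to the case where the generic singular support does not move. Assume that $\varphi$ is a morphism, and put
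\[
N=\varphi^*\OO(1),\qquad\mu={\rm pr}_{T*}(\zeta^n\cap\PP\gamma(\F)).
\]
The $n$-tuples of hyperplanes having a common point on a fiber of $\PP\gamma(\F)$ form a divisor, and its equation has coefficients in ${\rm H}^0(T,\OO(\mu))$. These coefficients define $\varphi$, so $\mu-N$ is effective. Let $\beta$ be a product of $d-1$ nef classes on $T$. The cycle class $\beta\cap\PP\gamma(\F)$ is a limit of effective ones, so Lemma \ref{dominate} gives $(\lambda\beta)\geq\epsilon(\mu\beta)\geq\epsilon(N\beta)$. With $b=\dim\varphi(T)$, we obtain
\[
(\lambda^d)\geq\epsilon^b(\lambda^{d-b}N^b).
\]
It thus suffices to show that $\lambda$ is big on a component of a general fiber of $\varphi$. On such a component the family still has maximal variation, and over a dense open subset the fibers of $SS(\F)$ lie in a fixed cone of dimension $n$. We replace $T$ by an alteration of this component. Then every component of $SS(\F)$ that dominates $T$ has the form $W\times T$, with $W\subseteq T^*X$.

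These components contribute zero to $\lambda$. So do the components whose image in $T$ has codimension at least two. A component whose image is a prime divisor contributes a positive multiple of that divisor, by Lemma \ref{dominate}. Hence $\lambda$ is the class of an effective divisor $D$. The complement $T^\circ$ of the images of all non-dominant components meets every prime divisor not contained in $D$.

Let $\G$ be a simple constituent of $\F[d]$. Its support is irreducible and dominates $T$, and $SS(\G)$ is a union of components of $SS(\F)$. So the support is $Z\times T$ for an integral closed subscheme $Z\subseteq X$. The only component of $SS(\G)$ with base $Z\times T$ is the conormal one. Remove from $Z$ its singular locus and the bases of the other dominant components, and call the result $U$. Over $U\times T^\circ$ the singular support of $\G$ is the conormal bundle, so $\G$ is a shifted locally constant sheaf on $U\times T^\circ$. The geometric generic fiber of $\G$ is the intermediate extension of its restriction to $U$.

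Suppose that $D$ is not big. Applying Proposition \ref{constant} to all the constituents, we see that $[\F_{\bar K}]$ is defined over an algebraically closed subfield $\kappa_0\subsetneq\bar K$. The orbit of the generic point in $T(\bar K)$ under ${\rm Aut}(\bar K/\kappa_0)$ is infinite, and all its points have the same class. This contradicts maximal variation.
\end{proof}

\section{Moduli spaces}\label{sM}

\subsection{Boundedness}

\begin{proposition}\label{bounded}
Let $X$ be smooth, connected and projective, and let $b$ be an integer. There is a horizontal family over a smooth projective scheme $T$ such that, for every $\kappa$, every perverse sheaf of degree at most $b$ on $X_\kappa$ has the class of the fiber at a point of $T(\kappa)$.
\end{proposition}

\begin{proof}
Such a sheaf has length at most $b$. By taking direct sums over products of parameter schemes, we reduce to simple sheaves $\F$. Below, ``bounded'' means bounded in terms of $X$, $\Lambda$ and $b$. Let $Z$ be the support of $\F$, of dimension $a$. The case $a=0$ is clear, so let $a\geq1$. The conormal variety of $Z$ occurs in $CC(\F)$ with multiplicity equal to the generic rank of $\F$ on $Z$. Hence this rank and the degree of $Z$ are bounded.

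Let $\pi\colon Z\to\PP^a$ be a general linear projection; it is finite and generically \'etale. Let $\G$ be the locally constant sheaf given by $\pi_*\F[-a]$ on a dense open subset, and let $L/\kappa(x)$ be the Galois extension it cuts out. The rank of $\G$ is bounded, and so is $[L:\kappa(x)]$, since $\Lambda$ is finite. The inverse image of a general line $l\subseteq\PP^a$ is a general linear section of $Z$. So $|\chi(l,\pi_*\F)|$ is bounded, by the pull-back formula and the index formula. The complex $\pi_*\F|_l[1-a]$ is perverse. By the Grothendieck--Ogg--Shafarevich formula, the sum of the Artin conductors of $\G|_l$ is bounded.

We bound the different of $L$. Choose general affine coordinates $x_1,\dots,x_a$. For a component $E$ of the branch divisor, let $\delta_i(E)$ be the Artin conductor of $\G$ at a point of $E$ on the geometric generic line in the direction $x_i$. The divisor $\Delta=\sum_{E,i}\delta_i(E)E$ has bounded degree. Let $w$ be a valuation of $L$ extending ${\rm ord}_E$. On a curve, the valuation of the different of a ramified Galois extension, normalized on the base, is at most one plus the largest break. It is therefore at most the Artin conductor of a faithful representation. Restricting to the generic line, we get
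\[
w(\partial z/\partial x_i)\geq-\delta_i(E)\qquad\text{if }w(z)\geq0.
\]
Take \'etale coordinates $z_1,\dots,z_a$ at the center of $w$ on the normalization of $\PP^a$ in $L$. The inverse different at $w$ is generated by $\det(\partial z_j/\partial x_i)$. Hence $\mathcal B^\vee\subseteq\mathcal B(\Delta)$.

By Lemma \ref{Cartier} and \eqref{eqCartier}, the space ${\rm H}^0(\PP^a,\mathcal B^\vee)$ generates the field $L$. A general element of it is primitive. Multiplying by an equation of $\Delta$, we see that $L$ is defined by a monic polynomial $h\in\kappa[x][y]$ of bounded total degree. Over a dense open subset of $Z$, the morphism
\[
f\colon Z\times_{\PP^a}\{h=0\}\longrightarrow X_\kappa
\]
is a torsor under a finite group, and it trivializes $\F$. So $\F$ is a constituent of a perverse cohomology sheaf of $f_!\Lambda$. The triples $(Z,\pi,h)$ lie in a family of finite type. By base change for $f_!$, all the sheaves $\F$ are therefore perverse constituents of geometric fibers of a single constructible complex on $X\times S$, with $S$ of finite type.

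We conclude by noetherian induction on $S$. At a geometric generic point of $S$, the finitely many constituents extend to families by Lemma \ref{extend}. By generic base change \cite[Th\'eor\`eme 1.9]{TF}, perverse cohomology and intermediate extension commute with passage to the fibers over a dense open subset. After shrinking it, the supports and the coverings that trivialize the constituents have geometrically irreducible fibers. Over this open subset, the fibers of our families are thus exactly the simple constituents. Finally, Theorem \ref{horizontal} makes the resulting family horizontal.
\end{proof}

\subsection{Quotients}

\begin{lemma}\label{descent}
{\rm 1.} Let $\Gamma\to S$ be a proper surjective map. A map $\Gamma\to M$ that is constant on its geometric fibers factors uniquely through a map $S\to M$.

{\rm 2.} Let $\F$ be a family over a projective scheme $T$. Suppose that the points whose fibers satisfy a given condition form a locally closed subset $T^\circ$, and that every class satisfying the condition occurs. If $T^\circ\to M$ is a proper surjective map whose geometric fibers are the $R_\F$-classes, then $M$ is a coarse moduli space.
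\end{lemma}

\begin{proof}
1. The image of $\Gamma$ in $S\times M$ is proper and universally bijective over $S$. A universal homeomorphism induces an isomorphism of perfections \cite[Lemma 3.8]{BS}.

2. Only (M1) needs a proof. Let $\G$ be a family over $S$ whose fibers satisfy the condition. By Lemma \ref{closed}, the set $\Gamma=\{(s,t)\mid[\G_s]=[\F_t]\}$ is closed in $S\times T$. It is proper and surjective over $S$, and it lies in $S\times T^\circ$. Apply 1 to $\Gamma\to T^\circ\to M$.
\end{proof}

We use two results special to characteristic $p$. Let $L$ be a nef line bundle on a projective scheme, and let $\mathbb E(L)$ be the closure of the union of the integral subschemes on which $L$ is not big. We say that $L$ is \emph{endowed with a map} if some morphism to a proper algebraic space lowers the dimension of exactly these subschemes. Keel's theorem \cite[Theorem 0.2]{Ke} states that $L$ is endowed with a map, or semi-ample, if and only if $L|_{\mathbb E(L)}$ is. Koll\'ar's theorem \cite[Theorem 6, Corollary 48]{Ko} states that a finite set-theoretic equivalence relation on an algebraic space $N$ has a quotient $N\to M$. This morphism is finite, its geometric fibers are the classes, and $M$ is a scheme if $N$ is quasi-projective.

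\begin{proposition}\label{quotient}
Let $T$ be a reduced projective scheme, let $R\subseteq T\times T$ be a closed equivalence relation, and let $L$ be a nef line bundle. Assume:
\begin{itemize}
\item[{\rm (a)}] The two pull-backs of $L$ to $R$ are numerically equivalent.
\item[{\rm (b)}] If $Z\subseteq T$ is integral and closed, and $R\cap(Z\times Z)\to Z$ is generically finite, then $L|_Z$ is big.
\end{itemize}
Then there is a surjective map from $T$ to a proper algebraic space $M$ whose geometric fibers are the $R$-classes. If $k=\Fp$, then $M$ can be taken projective, and $L$ is the pull-back of an ample class in ${\rm Pic}(M)_{\mathbf Q}$.
\end{proposition}

\begin{proof}
By (a), a curve contained in a class has $L$-degree zero. So the converse of (b) also holds. In particular, an integral curve has degree zero if and only if it lies in a class. We use noetherian induction on $T$. Recall that numerically trivial line bundles on projective schemes over $\Fp$ are torsion.

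Suppose first that $L$ is not big on some component $Z$. By (b) and semicontinuity, every class that meets $Z$ does so in positive dimension. Let $T'$ be the union of an ample divisor of $Z$ with the other components. It meets every class. By induction we have a quotient $T'\to M$. Lemma \ref{descent}.1, applied to $R\cap(T\times T')\to T$, extends it to $T$. The assertion on $L$ follows from (a).

Suppose now that $L$ is big on every component. Then $\mathbb E(L)\neq T$. By induction, $L|_{\mathbb E(L)}$ is endowed with a map, and it is semi-ample if $k=\Fp$; here a map becomes a morphism after composition with Frobenius. Keel's theorem and Stein factorization give a morphism $T\to N$ with connected fibers that contracts exactly the curves of degree zero. Its fibers are the connected components of the classes. So $R$ is the inverse image of a finite equivalence relation $R_N$ on $N$. We take $M=N/R_N$.

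If $k=\Fp$, a power of $L$ comes from an ample bundle $L_N$ on $N$. By (a), after taking a power, the two pull-backs of $L_N$ to $R_N$ are isomorphic. The cocycle condition fails by a unit on the reduced proper scheme underlying $R_N\times_NR_N$. This unit has finite order, so a further power of $L_N$ has a descent datum on perfections. It descends to the perfection of $M$ by \cite[Theorem 4.1]{BS}, and a power descends to $M$. This bundle is ample because $N\to M$ is finite and surjective.
\end{proof}

\subsection{Varieties with ample cotangent bundle}

\begin{theorem}\label{proper}
Let $X$ be smooth, connected and projective, with $\Omega_X$ ample. The classes of perverse sheaves with Euler characteristic $e$ have a proper coarse moduli space $M_e(X)$. If $k=\Fp$, it is projective, and it has an ample rational class whose pull-back by any horizontal family $\G$ over a smooth projective scheme is $\lambda(\G)$.
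\end{theorem}

\begin{proof}
By Corollary \ref{degree}.1 and Proposition \ref{bounded}, all these classes occur in a horizontal family $\F$ over a smooth projective scheme $T$. The Euler characteristic is locally constant in a family, so we may assume that it equals $e$ everywhere on $T$.

We apply Proposition \ref{quotient} to $R=R_\F$ and $L=\lambda(\F)$. This class is nef by Theorem \ref{positive}.1. Condition (a) is Theorem \ref{positive}.2, applied to the normalization of a curve in $R$. Condition (b) is Theorem \ref{positive}.3, applied to an alteration of $Z$. By Lemma \ref{descent}.2, the quotient is a coarse moduli space. The assertion on $\lambda(\G)$ follows by applying Theorem \ref{positive}.2 to the curves in the correspondence $\Gamma$ from the proof of Lemma \ref{descent}.2.
\end{proof}

\subsection{Projective schemes}

In this subsection we regard sheaves on $X$ as sheaves on $\PP^n$. The invariant $\rho$ detects the vertical components of the singular support.

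\begin{lemma}\label{drop}
Let $\F$ be a horizontal family on $\PP^n$ over a smooth connected curve $C$, with geometric generic point $\bar\eta$, and let $0\in C(k)$. Then $\rho(\F_0)\leq\rho(\F_{\bar\eta})$. Equality holds if and only if no component of $SS(\F)$ lies over $0$.
\end{lemma}

\begin{proof}
Let $g$ be a general cubic form. Call a point $(x,[\xi])$ of the fiber $\PP SS(\F)_0$ \emph{bad} if $g(x)=0$ and $dg_x\in k\xi$. These are $n$ independent linear conditions on $g$. A dominant component of $\PP SS(\F)$ meets this fiber in dimension $n-1$, and a component lying over $0$ has dimension $n$. So there are finitely many bad points, and none lies on a dominant component. They are the zeros of a section of a bundle with top Chern class $3H\,c_{n-1}(\Q(3))$. By Lemma \ref{dominate}, every component over $0$ contains one.

Let $t$ be a local parameter at $0$, and let $g'$ be a cubic form that vanishes at no bad point. Put $Y=\{g+tg'=0\}\subseteq\PP^n\times C$. Its conormal direction along $t=0$ is $dg+g'dt$, which does not lie in $SS(\F)$. After shrinking $C$, the scheme $Y$ is smooth over $C$ and properly $SS(\F)$-transversal. So $\F|_Y$ is perverse, and its singular support is the image of $SS(\F)|_Y$. After shrinking $C$ again, the characteristic points of $Y\to C$ are exactly the images of the bad points.

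At each such point $x$, the complex of vanishing cycles is concentrated in degree $-1$. It is non-zero, by the Milnor formula and the effectivity of $CC(\F|_Y)$. The cubics $Y_0$ and $Y_{\bar\eta}$ are properly transversal for $\F_0$ and $\F_{\bar\eta}$, and $\chi(\PP^n,\F_t)$ is constant. By Corollary \ref{degree}.2,
\[
\rho(\F_{\bar\eta})-\rho(\F_0)=\chi(Y_0,\F)-\chi(Y_{\bar\eta},\F)=\sum_x\dim\Phi_x^{-1}(\F|_Y).\qedhere
\]
\end{proof}

\begin{theorem}\label{general}
Let $X\subseteq\PP^n$ be a closed subscheme. The classes of perverse sheaves on $X$ with $\rho=e$ have a coarse moduli space $N_e(X)$, and it is a scheme. The assignment $\F\mapsto\PP CC(\F)$ is a map from $N_e(X)$ to the Chow variety of $\PP(T^*\PP^n)$.
\end{theorem}

\begin{proof}
We first assume that $k=\Fp$ and $X=\PP^n$. In any family, the function $\rho(\F_t)$ is constructible. Indeed, after an alteration it is constant on a dense open subset, by Theorem \ref{horizontal}, Proposition \ref{basechange}.1 and \eqref{eqrho}. By Corollary \ref{degree}.2 and Proposition \ref{bounded}, all classes with $\rho=e$ occur in a horizontal family $\F$ over a smooth projective scheme $T$. Replacing $T$ by alterations of the components of the closure of $T^\circ=\{\rho=e\}$, we may assume that $T^\circ$ is dense and that the Chow map $\varphi$ is a morphism. By Lemma \ref{drop}, $\rho$ is lower semicontinuous, so $T^\circ$ is open.

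Let $t\in T^\circ(k)$, and join it to a general point by a smooth curve $C\to T$. By Lemma \ref{drop}, $SS(\F|_C)$ has no component over the given point of $C$. By Proposition \ref{basechange}.1, its fiber there is $SS(\F_t)$, and
\begin{equation}\label{eqChow}
\varphi(t)=\PP CC(\F_t).
\end{equation}

Choose a smooth connected projective scheme $X'$ of dimension $n$ with ample cotangent bundle; a general complete intersection of large degree and codimension will do \cite{Xi}. General sections $s_0,\dots,s_n$ of a very ample bundle define a finite surjection $\pi\colon X'\to\PP^n$. For $x'\in X'$ and $(x,[\xi])\in\PP SS(\F_t)$, the requirements $\pi(x')=x$ and $d\pi_{x'}(\xi)=0$ impose $2n$ independent linear conditions on the sections. These pairs form a space of dimension at most $2n-1$, so a general $\pi$ is $SS(\F_t)$-transversal. Let $T^\pi\subseteq T^\circ$ be the set of points at which $\pi$ is transversal. It is stable under $R_\F$, and it is open by \eqref{eqChow}. Finitely many of these sets cover $T^\circ$.

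Fix one of them, and let $T'$ be its closure in $T$. After a further alteration, Lemma \ref{extend} gives a family $\F'$ on $X'$ over $T'$ that agrees with $\pi^*\F$ over a dense open subset. Let $t\in T^\pi(k)$, and take $C$ as above. Near $t$, the morphism $\pi\times1$ is $SS(\F|_C)$-transversal, so $\pi^*\F|_C$ is a horizontal family. Lemma \ref{closed} gives $[\F'_t]=[\pi^*\F_t]$. By Theorem \ref{proper}, $\F'$ defines a map $g$ from $T'$ to a projective scheme, namely a finite union of spaces $M_{e'}(X')$. On $T^\pi$ it is constant on $R_\F$-classes. Every constituent of $\F_t$ is a constituent of $\pi_*\pi^*\F_t$, by adjunction, and the length of $\F_t$ is bounded. So each fiber of $g$ contains only finitely many classes of $T^\pi$.

Let $T'\to\overline N$ be the Stein factorization of $g$. Let $B$ be a closed fiber of it that meets $T^\pi$. The open subset $B\cap T^\pi$ of $B$ is a finite disjoint union of its intersections with classes, and these are closed in $B$. Since $B$ is connected, it lies in one class. Hence $T^\pi$ is the inverse image of an open subscheme $N^\pi\subseteq\overline N$, and $R_\F$ induces a closed equivalence relation on $N^\pi$. This relation is proper over $N^\pi$, since $T^\pi$ is $R_\F$-stable in the projective scheme $T$. It is quasi-finite, since its classes lie in fibers of $g$. By Koll\'ar's theorem it has a quotient scheme.

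By Lemma \ref{descent}.1, the perfections of these quotients glue. The result is the perfection of a scheme $N_e(\PP^n)$ of finite type \cite[Proposition 3.13]{BS}. The map $T^\circ\to N_e(\PP^n)$ is proper and surjective, and its fibers are the classes. The target is separated because $R_\F$ is closed. By Lemma \ref{descent}, it is a coarse moduli space, and $\varphi$ descends to it.

For general $k$ and $X$, extend scalars from $\Fp$ to $k$. The set of points of $T_k$ whose fibers are supported on $X$ is constructible and stable under specialization, hence closed. It is also $R_\F$-stable. Its part in $T^\circ_k$ has closed image in $N_e(\PP^n)_k$, and this image is the required space by Lemma \ref{descent}.2.
\end{proof}

\subsection{An Artin--Schreier family}\label{ssAS}

We show that on $\PP^2$ the strata $N_e$ do not fit together into an algebraic space. Assume that there is a non-trivial character $\psi\colon\mathbf F_p\to\Lambda^\times$. Let $T$ be the complement of the origin in the projective plane with affine coordinates $(a,b)$. Let $\F$ be the extension by zero of $\mathcal L_\psi(ax+by)[2]$ to $\PP^2\times T$.

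By the action of ${\rm GL}_2$, the complex $\F$ is, smooth locally on $T$, a pull-back of the extension by zero of $\mathcal L_\psi(x/t)[2]$ over $\A^1_t$. The latter is ULA by \cite[Th\'eor\`eme 2.4.4]{KL}: one pulls back from the $x$-line to the blow-up of $\PP^2$ on which $x$ becomes a ruling, removes the exceptional section, and pushes forward. So $\F$ is a family.

Its fibers over the affine part of $T$ are pairwise distinct, and its fibers over the line at infinity are zero. A map from $T$ to an algebraic space whose fibers are the $R_\F$-classes would be generically finite and would contract a complete curve of self-intersection $1$. This is impossible. Hence the positivity assumption in Theorem \ref{proper} cannot be dropped, even if one restricts to a bounded set of sheaves.

\end{document}
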